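\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{prop}{Proposition}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{rema}[prop]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}

\title[The topology of nearly tangential minimal capillary surfaces]{The topology of nearly tangential\\ minimal capillary surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every compact orientable surface with boundary embeds in the unit ball of $\R^3$ as a minimal surface that meets the sphere orthogonally. We show that this fails for capillary angles close to $0$ or $\pi$. An embedded minimal capillary surface with angle $\theta$, genus $g$, and $k$ boundary components has genus zero as soon as $(g+k)\sin^2\theta$ is less than a universal constant. If its boundary is also connected, then it is a flat disk. More generally, on every closed support surface with positive mean curvature, such a surface is a graph over its wetting region. We make no assumption on stability, index, or area.
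\end{abstract}
\maketitle

\section{Introduction}

Let $S\subset\R^3$ be a closed connected embedded surface that bounds a bounded domain $\Omega$. Assume that the mean curvature of $S$ with respect to the outward unit normal $\nu$ is positive. Let $\Sigma\subset\cl\Omega$ be a compact connected embedded surface with $\Sigma\cap S=\partial\Sigma\neq\emptyset$ that is transverse to $S$ and divides $\Omega$ into two components. We denote one of them by $E$, the unit normal of $\Sigma$ pointing into $E$ by $N$, and the wetting region $S\cap\cl E$ by $W$. We say that $\Sigma$ is a \emph{minimal capillary surface} supported on $S$ with angle $0<\theta<\pi$ if $\Sigma$ is minimal and
\[
N\cdot\nu=\cos\theta\qquad\text{on }\partial\Sigma .
\]
Equivalently, $\Sigma$ is a critical point of $|\Sigma|-\cos(\theta)\,|W|$. Exchanging the two components of $\Omega\setminus\Sigma$ replaces $\theta$ by $\pi-\theta$.

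In the unit ball, the only such surfaces of disk type are flat. This goes back to J.~Nitsche \cite{Nitsche}; see also A.~Ros and R.~Souam \cite{RosSouam}. The \emph{topological realization problem} asks which other topological types occur. For $\theta=\pi/2$, it was posed by A.~Fraser and M.~Li \cite{FraserLi} and solved by M.~Karpukhin, R.~Kusner, P.~McGrath, and D.~Stern \cite{KKMS}: all compact orientable surfaces with boundary do. To our knowledge, it has remained open whether the same is true at every angle, and no topological type has been excluded at any angle. In this paper, we answer this question in the negative:
\begin{itemize}
\item[$\circ$] In the unit ball, each topological type of positive genus is excluded at all angles sufficiently close to $0$ or $\pi$.
\item[$\circ$] On a general support surface $S$, a minimal capillary surface is diffeomorphic to a domain in $S$ unless its topological complexity is at least of order $\sin^{-2}\theta$.
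\end{itemize}

\subsection*{Outline of the results}
We begin with the unit ball.

\begin{thm}\label{thm ball}
There is $\varepsilon>0$ with the following property. Let $\Sigma$ be a minimal capillary surface supported on the unit sphere with angle $\theta$, genus $g$, and $k$ boundary components. If
\[
(g+k)\,\sin^2\theta\leq\varepsilon,
\]
then $g=0$. Moreover, $\Sigma$ is a radial graph contained in $\{x\in\R^3:|\cos\theta|\leq|x|\leq1\}$.
\end{thm}

For $\theta=\pi/2$, A.~Carlotto, G.~Franz, and M.~Schulz \cite{CFS} have constructed examples of every genus with connected boundary. In the nearly tangential regime, Nitsche's theorem instead extends to surfaces of genus up to order $\sin^{-2}\theta$.

\begin{thm}\label{thm nitsche}
Let $\varepsilon$ be as in Theorem \ref{thm ball}. A minimal capillary surface supported on the unit sphere with angle $\theta$, genus $g$, and connected boundary is a flat disk if $(g+1)\sin^2\theta\leq\varepsilon$.
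\end{thm}

Both results are consequences of the following theorem, in which $S$ need not be convex or simply connected.

\begin{thm}\label{thm general}
Let $S\subset\R^3$ be a closed connected embedded surface with positive mean curvature and $\eta>0$. There is $\varepsilon>0$ with the following property. Let $\Sigma$ be a minimal capillary surface supported on $S$ with angle $0<\theta\leq\pi/2$, genus $g$, and $k$ boundary components. Assume that
\begin{align}\label{hypothesis}
(g+k)\,\sin^2\theta\leq\varepsilon .
\end{align}
Then there is $u\in C^\infty(W)$ such that
\begin{align*}
&\circ\qquad\Sigma=\{p-u(p)\,\nu(p):p\in W\},\\
&\circ\qquad u=0\text{ on }\partial W\text{ and }u>0\text{ in }W\setminus\partial W,\text{ and}\\
&\circ\qquad u+|\nabla^Su|\leq\eta\text{ in }W,
\end{align*}
and the nearest point projection to $S$ maps $\Sigma$ diffeomorphically onto $W$. In particular, $g$ is at most the genus of $S$.
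\end{thm}

\begin{rema}\label{total curvature remark}
Theorem \ref{thm general} also holds with \eqref{hypothesis} replaced by $\big(1+\int_\Sigma|K|\big)\sin^2\theta\leq\varepsilon$, where $K$ is the Gauss curvature of $\Sigma$. The proof below covers both cases.
\end{rema}

\begin{rema}
Our proof does not give an explicit value of $\varepsilon$. We expect the power of $\sin\theta$ in \eqref{hypothesis} to be optimal, but we do not prove this. We also do not decide whether each surface of genus zero with $k\geq3$ boundary components is realized in the ball at all small angles.
\end{rema}

\subsection*{Outline of related results}
For $\theta=\pi/2$, A.~Fraser and R.~Schoen \cite{FraserSchoen} have constructed examples of genus zero in the ball. For other angles, the ball contains pieces of catenoids and the embedded nonrotational annuli of I.~Fern\'andez, L.~Hauswirth, and P.~Mira \cite{FHM}.

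Earlier restrictions on the topology rely on stability. G.~Wang and C.~Xia \cite{WangXia} have classified the stable capillary hypersurfaces in a ball. O.~Chodosh, N.~Edelen, and C.~Li \cite{CEL} have proved graphicality at small angles for minimizers in a half-space, and related them to the one-phase Bernoulli problem. The work closest to Theorem \ref{thm general} is that of M.~Eichmair and T.~Koerber \cite{EK}. They show that weakly stable minimal capillary surfaces with nearly tangential angle on a closed support surface with positive mean curvature are small, almost round disks. Their graphicality estimate uses the curvature estimates and the Harnack inequality for stable minimal surfaces. These tools are not available here, since a surface of positive genus may have small unstable necks arbitrarily close to its boundary. For the regularity theory of stationary capillary varifolds, we refer to \cite{DEGL}.

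\subsection*{Outline of the arguments}
We extend $\nu$ to a vector field $X$ on $\cl\Omega$ with $|X|\leq1$ whose divergence along every plane is positive. The tilt $w=1-N\cdot X$ equals $1-\cos\theta$ on $\partial\Sigma$. We need to show that it is small on all of $\Sigma$.

\textbf{Step 1.} We estimate the area of the superlevel sets of $w$ in terms of the total curvature; see Proposition \ref{decay}. The main ingredient is a version with variable coefficients of the classical identity $\Delta^\Sigma\log(1-N\cdot e)=K$, where $e$ is a constant unit vector. In this estimate, the total curvature appears with the factor $1-\cos\theta$. By the Gauss--Bonnet theorem, \eqref{hypothesis} then implies that $|\Sigma|$ is bounded and that $\int_\Sigma w$ is small.

\textbf{Step 2.} We use a monotonicity formula of the type found by T.~Kagaya and Y.~Tonegawa \cite{KT} to transfer this information to all small scales. In small balls centered on $S$, the area of $\Sigma$ exceeds that of $W$ by at most a small error. The opposite inequality holds if the center does not lie in the interior of $W$; see Proposition \ref{density}.

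\textbf{Step 3.} We blow up at points of $\partial\Sigma$. A barrier argument, similar to that behind the Lipschitz estimate for the Bernoulli problem \cite{AC}, shows that $E$ cannot be thick near such a point. It follows that the limit of $\Sigma$ has at least as much mass on the limiting plane as the limit of $W$. By Step 2, no mass is left away from this plane; see Proposition \ref{flatness}. The interior regularity theorem of W.~Allard \cite{Allard} then excludes necks at every scale.

\section{Tilt estimates}\label{section tilt}

The notation for the support surface, including the distance function $d$ and the vector field $X$, is fixed in Appendix \ref{appendix support}. Basic identities for minimal capillary surfaces are collected in Appendix \ref{appendix capillary}. Here and below, $C$ denotes positive constants that depend only on $S$.

Throughout this section, $\Sigma$ is a minimal capillary surface supported on $S$ with angle $0<\theta\leq\pi/2$. We abbreviate
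\[
w=1-N\cdot X,\qquad a(t)=|\{x\in\Sigma:w(x)>t\}|,\qquad\text{and}\qquad\mathcal K=\int_\Sigma|K|.
\]
Our goal is to estimate $a(t)$ in terms of $|\Sigma|$ and $\mathcal K$.

By Lemma \ref{vector field}, $0<w\leq2$ in $\Sigma$ and $w=1-\cos\theta$ on $\partial\Sigma$. Moreover,
\begin{align}\label{tangential part}
|X^\top|^2=|X|^2-(1-w)^2\leq2\,w-w^2\qquad\text{and}\qquad|N-X|^2\leq2\,w,
\end{align}
where $\top$ denotes the projection to the tangent plane of $\Sigma$. Let $A$ be the shape operator of $\Sigma$, that is, $Ae=D_eN$. We define the tangent vector fields
\[
B=(D_NX)^\top\qquad\text{and}\qquad V=B-AX^\top .
\]

\begin{lem}\label{pointwise}
The following hold on $\Sigma$.
\begin{align}
&\circ\qquad\nabla w=-B-AX^\top\label{gradient}\\
&\circ\qquad|B|^2\leq C\,w\label{B bound}\\
&\circ\qquad\dv_\Sigma\left(\frac Vw\right)\geq K-\frac Cw\label{log inequality}
\end{align}
\end{lem}

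\begin{proof}
Since $DX=D^2\rho$ is symmetric, we have \eqref{gradient}.

Where $d\leq d_0/4$, Lemma \ref{vector field} gives $D_XX=\lambda\,X$ with $|\lambda|\leq C$. There, $B=(D_{N-X}X)^\top+\lambda\,X^\top$, and \eqref{B bound} follows from \eqref{tangential part}. Where $d\geq d_0/4$, the function $w\geq1-|X|$ is bounded below by a positive constant, so \eqref{B bound} holds as well.

Let $e_1,\,e_2$ be an orthonormal tangent frame. Since $\Sigma$ is minimal, we have $\Delta^\Sigma N=-|A|^2\,N$ and $\dv_\Sigma Y^\top=\dv_\Sigma Y$ for every vector field $Y$ along $\Sigma$. Writing $AX^\top=\sum_{\alpha=1}^3X_\alpha\,\nabla N_\alpha$, we compute
\begin{align*}
\dv_\Sigma(AX^\top)&=-|A|^2\,(1-w)+\sum_{i=1}^2D^2\rho(e_i,Ae_i),\\
\dv_\Sigma B&=\sum_{i=1}^2D^3\rho(e_i,e_i,N)+\sum_{i=1}^2D^2\rho(e_i,Ae_i).
\end{align*}
The terms linear in $A$ cancel in the difference, so that $\dv_\Sigma V\geq|A|^2\,(1-w)-C$. By \eqref{gradient},
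\begin{align}\label{V dot}
V\cdot\nabla w=|AX^\top|^2-|B|^2 .
\end{align}
As $A$ is trace-free, $|AX^\top|^2=\frac12\,|A|^2\,|X^\top|^2$. Using \eqref{tangential part}, we arrive at
\[
\dv_\Sigma\left(\frac Vw\right)\geq|A|^2\left(\frac{1-w}w-\frac{2\,w-w^2}{2\,w^2}\right)-\frac Cw=-\frac12\,|A|^2-\frac Cw .
\]
This is \eqref{log inequality}, because $K=-\frac12\,|A|^2$.
\end{proof}

\begin{lem}\label{dyadic}
For every $t\geq1-\cos\theta$,
\[
a(2\,t)^2\leq C\,\big(a(t)-a(2\,t)\big)\,\big(t\,\mathcal K+a(t)\big).
\]
\end{lem}

\begin{proof}
Let $Z=\{x\in\Sigma:t<w(x)<2\,t\}$ and $\psi=\min\{1,\max\{w/t-1,0\}\}$. The Lipschitz function $\psi$ vanishes on $\partial\Sigma$. Almost everywhere, $\nabla\psi=\nabla w/t$ in $Z$ and $\nabla\psi=0$ outside $Z$.

By Lemma \ref{vector field}, the divergence theorem, and \eqref{tangential part},
\begin{align}\label{first test}
\kappa\,a(2\,t)\leq\int_\Sigma\psi\,\dv_\Sigma X=-\frac1t\int_Z\nabla w\cdot X^\top\leq\frac2{\sqrt t}\int_Z|\nabla w|.
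\end{align}
Next, we multiply \eqref{log inequality} by $\psi$ and integrate by parts. In view of \eqref{V dot}, this gives
\[
\frac1t\int_Z\frac{|AX^\top|^2-|B|^2}w\leq\mathcal K+\frac Ct\,a(t).
\]
Together with \eqref{gradient} and \eqref{B bound}, we obtain
\begin{align}\label{second test}
\int_Z|\nabla w|^2\leq4\,t\int_Z\frac{|AX^\top|^2+|B|^2}w\leq C\,t\,\big(t\,\mathcal K+a(t)\big).
\end{align}
Since $|Z|\leq a(t)-a(2\,t)$, the claim follows from \eqref{first test}, \eqref{second test}, and the Cauchy--Schwarz inequality.
\end{proof}

\begin{prop}\label{decay}
There is $0<\gamma<1$ depending only on $S$ such that, for every integer $n\geq0$,
\[
a\big(2^n\,(1-\cos\theta)\big)\leq\max\big\{\gamma^n\,|\Sigma|,\ 2^n\,(1-\cos\theta)\,\mathcal K\big\}.
\]
\end{prop}

\begin{proof}
Let $t\geq1-\cos\theta$. If $a(t)>t\,\mathcal K$, then Lemma \ref{dyadic} shows that the quotient $q=a(2\,t)/a(t)$ satisfies $q^2\leq2\,C\,(1-q)$. Hence $q\leq\gamma$ for some $\gamma<1$ that depends only on $C$. If $a(t)\leq t\,\mathcal K$, then also $a(2\,t)\leq t\,\mathcal K$. In either case,
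\[
a(2\,t)\leq\max\{\gamma\,a(t),\,t\,\mathcal K\}.
\]
We conclude by induction on $n$.
\end{proof}

\begin{lem}\label{gauss bonnet}
If $\Sigma$ has genus $g$ and $k$ boundary components, then
\[
\mathcal K\leq4\,\pi\,(g+k)+C\,(1+|\Sigma|).
\]
\end{lem}

\begin{proof}
By \eqref{conormal} and the divergence theorem,
\[
\sin(\theta)\,|\partial\Sigma|=\int_\Sigma\dv_\Sigma X\leq C\,|\Sigma|.
\]
Let $\vec k$ be the curvature vector of $\partial\Sigma$. The geodesic curvatures of this curve in $\Sigma$ and in $W$ are $-\vec k\cdot\mu$ and $-\vec k\cdot m$, and $|\vec k\cdot\nu|\leq C$. We apply the Gauss--Bonnet theorem to both $\Sigma$ and $W$. With \eqref{conormal}, this yields
\[
\mathcal K\leq2\,\pi\,\big(\cos(\theta)\,\chi(W)-\chi(\Sigma)\big)+C+C\sin(\theta)\,|\partial\Sigma|.
\]
Each component of $W$ has nonempty boundary, so $\chi(W)\leq k$. Finally, $-\chi(\Sigma)=2\,g+k-2$.
\end{proof}

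\section{Density estimates}\label{section density}

We keep the notation of Section \ref{section tilt}. Given a minimal capillary surface $\Sigma$ supported on $S$ with angle $0<\theta\leq\pi/2$, a point $y\in S$, and $r>0$, we let
\[
\Theta(y,r)=\frac{|\Sigma\cap B_r(y)|-\cos(\theta)\,|W\cap B_r(y)|}{\pi\,r^2}.
\]
In this section, we bound $\Theta$ at all small scales. The following lemma is a variant of the monotonicity formula in \cite{KT}. We include a proof because the constants have to be independent of $\theta$.

\begin{lem}\label{monotonicity}
There is $r_0>0$ depending only on $S$ such that, for all $y\in S$ and $0<s<r\leq r_0$,
\begin{align}
&\circ\qquad|\Sigma\cap B_r(y)|\leq C\,(1+|\Sigma|)\,r^2\text{ and}\label{area ratio}\\
&\circ\qquad\Theta(y,s)\leq\Theta(y,r)+C\,(1+|\Sigma|)\,r.\label{almost monotone}
\end{align}
\end{lem}

\begin{proof}
We may assume that $y=0$. For $r_0$ small, the vector field
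\[
Y(x)=x-\big(\Pi(x)\cdot\nu(\Pi(x))\big)\,\nu(\Pi(x))
\]
is smooth in $B_{2\,r_0}(0)$ and tangent to $S$. It satisfies $|Y-x|\leq C\,|x|^2$ and $|DY-\operatorname{Id}|\leq C\,|x|$.

Let $\phi$ be a smooth nonincreasing function that equals $1$ near $0$ and vanishes on $[1,\infty)$. Put $\phi_t=\phi(|x|/t)$ and $q_t=t\,\partial_t\phi_t\geq0$ for $0<t\leq r_0$. For a plane $P$ with unit normal $n$,
\[
\left|\dv_P(\phi_t\,Y)-2\,\phi_t+q_t-q_t\,\frac{(x\cdot n)^2}{|x|^2}\right|\leq C\,t\,(\phi_t+q_t).
\]
The term with $(x\cdot n)^2$ is nonnegative on $\Sigma$ and at most $C\,t^2\,q_t$ on $S$. Let
\[
I(t)=t^{-2}\int_\Sigma\phi_t,\qquad J(t)=t^{-2}\int_W\phi_t,\qquad\text{and}\qquad M=I+J.
\]
Then $\int_\Sigma(q_t-2\,\phi_t)=t^3\,I'$ and $\int_\Sigma(q_t+\phi_t)=t^3\,I'+3\,t^2\,I$, and likewise for $W$ and $J$. Thus, \eqref{first variation} applied to $\phi_t\,Y$ gives
\[
I'-\cos(\theta)\,J'\geq-C\,(t\,M'+3\,M).
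\]
Integrating from $s$ to $r$, we find that
\begin{align}\label{integrated}
I(s)-\cos(\theta)\,J(s)\leq I(r)-\cos(\theta)\,J(r)+C\,r\,M(r)+2\,C\int_s^rM(t)\,dt .
\end{align}
Here $C$ does not depend on $\phi$, so we may let $\phi$ increase to the indicator function of $[0,1)$. Note that $J\leq C$. Taking $r=r_0$ in \eqref{integrated} and using Gr\"onwall's inequality, we obtain \eqref{area ratio}. Inserting \eqref{area ratio} into \eqref{integrated}, we obtain \eqref{almost monotone}.
\end{proof}

For the rest of this section and in Section \ref{section blowup}, we consider a sequence of minimal capillary surfaces $\Sigma_j$ supported on $S$ with angles $\theta_j$ such that, as $j\to\infty$,
\begin{align}\label{sequence}
\theta_j\to0\qquad\text{and}\qquad\mathcal K_j\,\sin^2\theta_j=o(1)\,(1+|\Sigma_j|).
\end{align}
The subscript $j$ indicates objects associated with $\Sigma_j$.

\begin{lem}\label{small tilt}
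We have $|\Sigma_j|=O(1)$, $\int_{\Sigma_j}w_j=o(1)$, and $\max_{\Sigma_j}d=o(1)$.
\end{lem}

\begin{proof}
Fix $n\geq0$ and let $t_j=2^n\,(1-\cos\theta_j)\leq2^n\sin^2\theta_j$. By Proposition \ref{decay} and \eqref{sequence},
\[
\int_{\Sigma_j}w_j\leq t_j\,|\Sigma_j|+2\,a_j(t_j)\leq\big(2\,\gamma^n+o(1)\big)\,(1+|\Sigma_j|).
\]
Since $n$ is arbitrary, $\int_{\Sigma_j}w_j=o(1)\,(1+|\Sigma_j|)$.

For $f\in C^1(\R^3)$, the divergence theorem in $E_j$ gives
\begin{align}\label{comparison}
\int_{\Sigma_j}f-\int_{W_j}f=\int_{\Sigma_j}f\,w_j-\int_{E_j}\dv(f\,X).
\end{align}
We take $f=1$ and use that $\dv X>0$ to see that $|\Sigma_j|\leq|S|+o(1)\,(1+|\Sigma_j|)$. This proves the first two claims.

Let $\delta>0$. On $\{d\geq\delta\}$, the function $w_j\geq1-|X|$ is bounded below by a positive constant independent of $j$. Hence $|\Sigma_j\cap\{d\geq\delta\}|=o(1)$. By \eqref{lower density}, $\Sigma_j\cap\{d\geq2\,\delta\}=\emptyset$ for all large $j$.
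\end{proof}

\begin{prop}\label{density}
Let $y_j\in S$ and $r_j>0$ with $r_j\to0$. Then
\begin{align}\label{upper}
\limsup_{j\to\infty}\Theta_j(y_j,r_j)\leq0 .
\end{align}
If, in addition, $y_j\in\cl(S\setminus W_j)$ for all $j$, then
\begin{align}\label{lower}
\liminf_{j\to\infty}\Theta_j(y_j,r_j)\geq0 .
\end{align}
\end{prop}

\begin{proof}
As $s\to0$, $\Theta_j(y,s)$ tends to $0$ if $y\in S\setminus W_j$ and to $(1-\cos\theta_j)/2$ if $y\in\partial\Sigma_j$. Thus, \eqref{lower} follows from \eqref{almost monotone} and Lemma \ref{small tilt}.

In proving \eqref{upper}, we may pass to subsequences. We can therefore assume that $y_j\to y$ and that the area measures of $\Sigma_j$ and $W_j$ converge weakly to measures $\sigma$ and $\omega$. Clearly, $\omega$ is bounded by the area measure of $S$.

For small $\delta>0$, the set $\{d>\delta\}$ is connected and, by Lemma \ref{small tilt}, disjoint from $\Sigma_j$ for large $j$. Along a further subsequence, either $|E_j|\to0$ or $|\Omega\setminus E_j|\to0$. The right side of \eqref{comparison} tends to $0$ in the first case and to $-\int_Sf$ in the second case. In both cases, $\sigma\leq\omega$.

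For small fixed $r>0$, we have $\omega(\partial B_r(y))=0$, and hence
\[
\limsup_{j\to\infty}|\Sigma_j\cap B_r(y_j)|\leq\sigma(\cl B_r(y))\leq\omega(B_r(y))=\lim_{j\to\infty}|W_j\cap B_r(y_j)|.
\]
That is, $\limsup_{j\to\infty}\Theta_j(y_j,r)\leq0$. By \eqref{almost monotone}, $\limsup_{j\to\infty}\Theta_j(y_j,r_j)\leq O(1)\,r$, uniformly in $r$. Letting $r\to0$, we obtain \eqref{upper}.
\end{proof}

\section{Blowup limits at the contact line}\label{section blowup}

We continue to assume \eqref{sequence}. Let $y_j\in\partial\Sigma_j$ and $r_j>0$ with $r_j\to0$. In this section, we show that $\Sigma_j\cap B_{r_j}(y_j)$ lies within distance $o(1)\,r_j$ of $S$.

We translate $y_j$ to the origin, rotate $\nu(y_j)$ to $-e_3$, and dilate by the factor $1/r_j$. The images of $S,\,\Omega,\,\Sigma_j,\,E_j,\,W_j$ are denoted by $\tilde S_j,\,\tilde\Omega_j,\,\tilde\Sigma_j,\,\tilde E_j,\,\tilde W_j$. Note that $0\in\partial\tilde\Sigma_j$. On each bounded set and for large $j$, $\tilde S_j$ is the graph of a function $f_j$ over $P=\{x_3=0\}$, and $\tilde\Omega_j$ is the region above this graph. Moreover, $f_j\to0$ locally smoothly.

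\begin{lem}\label{barrier}
There are no $p\in P$ and $\delta>0$ such that, for infinitely many $j$,
\[
\tilde\Sigma_j\cap B_\delta(p)=\emptyset\qquad\text{and}\qquad\tilde\Omega_j\cap B_\delta(p)\subset\tilde E_j .
\]
\end{lem}

\begin{proof}
Suppose that such $p$ and $\delta$ exist, and pass to the corresponding subsequence. Since $0\in\tilde\Sigma_j$, we have $|p|\geq\delta$. Let $R=2\,|p|$ and let $\varrho$ be the distance to the vertical line through $p$. Define
\[
Q=\{x\in\R^3:\delta/2\leq\varrho\leq2\,R\text{ and }|x_3|\leq\delta\},\qquad v(\varrho)=\frac{\delta^2}8\left(\frac1\varrho-\frac1R\right),\qquad F=x_3-v(\varrho).
\]
In $Q$, we have $v\leq\delta/4$ and $c\leq-v'\leq1/2$, where $c=\delta^2/(32\,R^2)$. Moreover,
\begin{align}\label{subsolution}
v''+(1+v'^{\,2})\,\frac{v'}\varrho=\frac{\delta^2}{8\,\varrho^3}\,(1-v'^{\,2})>0 .
\end{align}
Thus, $v$ is a strict subsolution of the minimal surface equation.

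Let $b_j$ be the minimum of $F$ on $\tilde\Sigma_j\cap Q$, and let $q_j$ be a point where it is attained. Then $b_j\leq F(0)<0$, so that $-o(1)\leq x_3<v(\varrho)\leq\delta/4$ at $q_j$. The case $\varrho(q_j)=\delta/2$ is impossible for large $j$, since then $q_j\in B_\delta(p)$. So is the case $\varrho(q_j)=2\,R$, since $v(2\,R)<0$. It follows that $q_j$ is an interior point of $Q$. By \eqref{subsolution}, a minimal surface cannot touch the graph of $v+b_j$ from above at an interior point. Therefore, $q_j\in\partial\tilde\Sigma_j$.

The set $U_j=\{x\in\tilde\Omega_j\cap Q:F(x)<b_j\}$ is disjoint from $\tilde\Sigma_j$. Starting at a point of $U_j$, move radially toward the axis while keeping $x_3-f_j$ constant. For large $j$, the function $v-f_j$ increases along this path. Hence the path stays in $U_j$ until it reaches a point with $\varrho=\delta/2$, which lies in $B_\delta(p)$. This shows that $U_j\subset\tilde E_j$, and consequently
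\begin{align}\label{wet side}
\{x\in\tilde S_j\cap Q:F(x)<b_j\}\subset\tilde W_j .
\end{align}

Let $G_j$ be the part of $DF(q_j)$ that is tangent to $\tilde S_j$. Then $|G_j|\geq c-o(1)$. Since $q_j\in\partial\tilde W_j$, \eqref{wet side} implies that $G_j/|G_j|$ is the outward co-normal of $\tilde W_j$ at $q_j$. As $F|_{\tilde\Sigma_j}$ has a local minimum at $q_j$, its derivative in the direction of the outward co-normal $\mu$ of $\tilde\Sigma_j$ is nonpositive there. Using \eqref{conormal} and $|DF|\leq2$, we conclude that
\[
0\geq DF(q_j)\cdot\mu\geq\cos(\theta_j)\,|G_j|-2\sin\theta_j\geq c-o(1).
\]
This is a contradiction.
\end{proof}

\begin{prop}\label{flatness}
We have $\sup\{d(x):x\in\Sigma_j\cap B_{r_j}(y_j)\}=o(1)\,r_j$.
\end{prop}

\begin{proof}
Suppose not. After passing to a subsequence, there are $x_j\in\tilde\Sigma_j$ that converge to a point $x$ with $x\cdot e_3>0$. By \eqref{area ratio} and Lemma \ref{small tilt}, we may also assume that the area measures of $\tilde\Sigma_j$ and $\tilde W_j$ converge weakly to Radon measures $\sigma$ and $\omega$. The measure $\omega$ is bounded by the area measure of $P$. In particular, it vanishes on spheres. By \eqref{lower density},
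\begin{align}\label{interior mass}
\sigma(\R^3\setminus P)>0 .
\end{align}
By \eqref{upper}, applied with the radii $R\,r_j$,
\begin{align}\label{total mass}
\sigma(B_R(0))\leq\omega(B_R(0))\qquad\text{for every }R>0 .
\end{align}

We claim that, for every $p\in P$ and all sufficiently small $r>0$,
\begin{align}\label{claim}
\sigma(\cl B_r(p))\geq\omega(\cl B_r(p)).
\end{align}
Let $T_j=\cl(\tilde S_j\setminus\tilde W_j)$, and note that $\partial\tilde\Sigma_j\subset T_j$. We distinguish two cases.

Case 1: $\liminf_{j\to\infty}\dist(p,T_j)=0$.

Along a subsequence, there are $p_j\in T_j$ with $p_j\to p$. By \eqref{lower},
\[
|\tilde\Sigma_j\cap B_r(p_j)|\geq|\tilde W_j\cap B_r(p_j)|-o(1)
\]
for each $r>0$. Passing to the limit gives \eqref{claim}.

Case 2: There is $\delta>0$ such that $T_j\cap B_\delta(p)=\emptyset$ for all large $j$.

Then $\tilde S_j\cap B_\delta(p)\subset\tilde W_j$. Assume for a moment that $\tilde\Sigma_j\cap B_{\delta'}(p)=\emptyset$ for some $0<\delta'<\delta$ and all large $j$. The connected set $\tilde\Omega_j\cap B_{\delta'}(p)$ then avoids $\tilde\Sigma_j$ and borders on $\tilde W_j$, so it is contained in $\tilde E_j$. This is excluded by Lemma \ref{barrier}. Hence, along a subsequence, there are $p_j\in\tilde\Sigma_j$ with $p_j\to p$. Since $\tilde\Sigma_j$ has no boundary in $B_\delta(p)$, \eqref{lower density} gives
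\[
\sigma(\cl B_r(p))\geq\pi\,r^2\geq\omega(\cl B_r(p))
\]
for all $0<r<\delta$. This proves \eqref{claim}.

By \eqref{claim} and the differentiation theorem for Radon measures \cite[Lemma 2.13]{Mattila}, we have $\sigma(P\cap B_R(0))\geq\omega(B_R(0))$ for every $R>0$. Comparing with \eqref{total mass}, we see that $\sigma(\R^3\setminus P)=0$. This contradicts \eqref{interior mass}.
\end{proof}

\section{Proof of Theorems \ref{thm ball}, \ref{thm nitsche}, and \ref{thm general}}

We first combine Propositions \ref{density} and \ref{flatness} to estimate the tilt pointwise. By Lemma \ref{small tilt}, the nearest point projection $\Pi$ is smooth near $\Sigma_j$ for large $j$.

\begin{prop}\label{pointwise tilt}
Assume \eqref{sequence}. Then $\min_{\Sigma_j}N_j\cdot(\nu\circ\Pi)\to1$.
\end{prop}

\begin{proof}
Each $\Sigma_j$ is connected, and $N_j\cdot\nu=\cos\theta_j\to1$ on $\partial\Sigma_j$. It therefore suffices to show that every sequence $x_j\in\Sigma_j\setminus\partial\Sigma_j$ has a subsequence along which $|N_j(x_j)\cdot\nu(\Pi(x_j))|\to1$.

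Let $d_j=d(x_j)>0$ and
\[
r_j=\min\big\{\dist(x_j,\partial\Sigma_j),\,\sqrt{d_j}\,\big\}.
\]
By Lemma \ref{small tilt}, $r_j\to0$. Moreover,
\begin{align}\label{shallow}
d_j=o(1)\,r_j .
\end{align}
This is clear for those $j$ with $r_j=\sqrt{d_j}$. For the remaining $j$, it follows from Proposition \ref{flatness}, applied with radius $2\,r_j$ at a point of $\partial\Sigma_j$ closest to $x_j$.

By \eqref{upper} and \eqref{shallow},
\[
|\Sigma_j\cap B_{r_j}(x_j)|\leq|\Sigma_j\cap B_{r_j+d_j}(\Pi(x_j))|\leq(1+o(1))\,\pi\,r_j^2 .
\]
Since $\partial\Sigma_j\cap B_{r_j}(x_j)=\emptyset$, Lemma \ref{allard} applies. Along a subsequence, the surfaces $(\Sigma_j-x_j)/r_j$ converge in $C^1$ near the origin to a surface that contains the origin in its interior. We may assume that $\nu(\Pi(x_j))\to e$. By \eqref{shallow}, the limiting surface lies in the half-space $\{x\in\R^3:x\cdot e\leq0\}$. Its normal at the origin is therefore $\pm\,e$, as required.
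\end{proof}

\begin{proof}[Proof of Theorem \ref{thm general}]
Suppose that the theorem fails for some $S$ and $\eta$. Then there are minimal capillary surfaces $\Sigma_j$ with angles $0<\theta_j\leq\pi/2$ and $(g_j+k_j)\sin^2\theta_j\to0$ for which the conclusion does not hold. Since $k_j\geq1$, we have $\theta_j\to0$. By Lemma \ref{gauss bonnet}, \eqref{sequence} is satisfied. In the setting of Remark \ref{total curvature remark}, \eqref{sequence} holds by assumption.

Let $j$ be large. By Lemma \ref{small tilt} and Proposition \ref{pointwise tilt}, $\Sigma_j\subset\{d<d_0\}$ and $N_j\cdot(\nu\circ\Pi)>0$ on $\Sigma_j$. Given $p\in S$, consider the segment $t\mapsto p-t\,\nu(p)$, $0<t<d_0$. It is transverse to $\Sigma_j$. Since $N_j$ points into $E_j$, it leaves $E_j$ at each intersection with $\Sigma_j$. Hence it meets $\Sigma_j$ at most once, and it does not meet $\Sigma_j$ at all unless it starts in $E_j$. As $\theta_j<\pi/2$, the segment starts in $E_j$ exactly when $p\in W_j\setminus\partial W_j$.

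It follows that $\Pi$ restricts to an injective immersion $\Sigma_j\to W_j$ that fixes $\partial\Sigma_j=\partial W_j$ and maps the interior to the interior. Its image is open and closed in $W_j$. Every component of $W_j$ has nonempty boundary, so the image is all of $W_j$. Thus, $\Sigma_j$ is the normal graph of a function $u_j\in C^\infty(W_j)$ that vanishes on $\partial W_j$ and is positive elsewhere. By Lemma \ref{small tilt} and Proposition \ref{pointwise tilt}, $u_j+|\nabla^Su_j|\to0$ uniformly. This contradicts the choice of $\Sigma_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm ball}]
We may assume that $\theta\leq\pi/2$. Let $\varepsilon<1$ be as in Theorem \ref{thm general} for the unit sphere and $\eta=1/2$. Then $\Sigma$ is a radial graph over a domain in the sphere, so $g=0$ and $x\cdot N$ has no zeros. Since $x\cdot N=\cos\theta>0$ on $\partial\Sigma$, this function is positive. Hence
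\[
\Delta^\Sigma(x\cdot N)=-|A|^2\,(x\cdot N)\leq0 .
\]
By the maximum principle, $|x|\geq x\cdot N\geq\cos\theta$ on $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm nitsche}]
By Theorem \ref{thm ball}, the surface has genus zero, so it is a disk. A disk of constant mean curvature in the unit ball that meets the sphere at a constant angle is totally umbilical; see \cite{Nitsche,RosSouam}. Being minimal, it is flat.
\end{proof}

\appendix

\section{Support surfaces with positive mean curvature}\label{appendix support}

Let $S$, $\Omega$, and $\nu$ be as in the introduction. We write $d$ for the distance to $S$ in $\cl\Omega$ and $\Pi$ for the nearest point projection to $S$. Fix $d_0>0$ and $H_0>0$ such that $d$ and $\Pi$ are smooth and $-\Delta d\geq H_0$ on $\{d\leq d_0\}$. For a plane $P$ with orthonormal basis $e_1,\,e_2$ and a vector field $Y$, we put $\dv_PY=e_1\cdot D_{e_1}Y+e_2\cdot D_{e_2}Y$.

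The following construction is well known; compare \cite{HL}. For the unit ball, one can simply take $X=x$.

\begin{lem}\label{vector field}
There are $\rho\in C^\infty(\cl\Omega)$ and $\kappa>0$ such that $X=D\rho$ has the following properties.
\begin{align*}
&\circ\qquad X=\nu\text{ on }S\text{ and }|X|<1\text{ in }\Omega.\\
&\circ\qquad\dv_PX\geq\kappa\text{ in }\cl\Omega\text{ for every plane }P.\text{ In particular, }\dv X>0.\\
&\circ\qquad D_XX=\lambda\,X\text{ on }\{d\leq d_0/4\}\text{ for a bounded function }\lambda.
\end{align*}
\end{lem}

\begin{proof}
Given $\Lambda>0$, let $\phi(t)=\exp(-\Lambda\,t/(d_0-t))$ for $0\leq t<d_0$ and $\phi(t)=0$ for $t\geq d_0$. Note that $-\phi'\geq(\Lambda/d_0)\,\phi$. The vector field $X_0=-\phi(d)\,Dd$ is the gradient of a function $\rho_0\in C^\infty(\cl\Omega)$.

Let $P$ be a plane with unit normal $n$, and let $\tau=1-(n\cdot Dd)^2$. Since $D^2d(Dd,\,\cdot\,)=0$, we have $|D^2d(n,n)|\leq C\,\tau$ on $\{d\leq d_0\}$. For $\Lambda$ large, it follows that
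\[
\dv_PX_0=-\phi'(d)\,\tau+\phi(d)\,\big({-\Delta d}+D^2d(n,n)\big)\geq H_0\,\phi(d).
\]
Moreover, $D_{X_0}X_0=-\phi'(d)\,X_0$.

Let $\zeta\in C^\infty(\cl\Omega)$ be equal to $0$ on $\{d\leq d_0/4\}$ and equal to $1$ on $\{d\geq d_0/2\}$. The function $\phi(d)$ is bounded away from $0$ on $\{d\leq d_0/2\}$ and bounded away from $1$ on $\{d\geq d_0/4\}$. Therefore, $\rho=\rho_0+\beta\,\zeta\,|x|^2$ has the required properties for all sufficiently small $\beta>0$.
\end{proof}

\section{Minimal capillary surfaces}\label{appendix capillary}

Let $\Sigma$ be a minimal capillary surface supported on $S$ with angle $\theta$. We denote by $\mu$ and $m$ the outward co-normals of $\partial\Sigma$ in $\Sigma$ and in $W$. Since $\theta$ is the dihedral angle of $E$ along $\partial\Sigma$,
\begin{align}\label{conormal}
\mu=\cos(\theta)\,m+\sin(\theta)\,\nu .
\end{align}
Let $Y$ be a $C^1$ vector field with $Y\cdot\nu=0$ on $S$. The divergence theorem on $\Sigma$ and on $W$ gives
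\begin{align}\label{first variation}
\int_\Sigma\dv_\Sigma Y=\cos(\theta)\int_W\dv_SY .
\end{align}

We use two standard interior results. First, the monotonicity formula for minimal surfaces \cite[\S17]{Simon} shows that
\begin{align}\label{lower density}
|\Sigma\cap B_r(x)|\geq\pi\,r^2\qquad\text{whenever }x\in\Sigma\text{ and }\partial\Sigma\cap B_r(x)=\emptyset .
\end{align}
Second, we need the following special case of Allard's theorem \cite{Allard}; see also \cite[\S24]{Simon}.

\begin{lem}\label{allard}
There is $0<\varepsilon_0<1$ with the following property. Let $M$ be a minimal surface that is properly embedded in $B_1(0)\subset\R^3$ with $0\in M$ and $|M|\leq(1+\varepsilon_0)\,\pi$. Then, after a rotation, $M\cap B_{\varepsilon_0}(0)$ is the intersection of $B_{\varepsilon_0}(0)$ with the graph of a function on the disk of radius $\varepsilon_0$ whose $C^{1,1/2}$-norm is bounded by a universal constant.
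\end{lem}

\end{document}
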